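\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rectifiability of PI spaces with Euclidean tangents]{\bf Metric spaces with Euclidean tangents and a Poincar\'e inequality are rectifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complete doubling metric measure space which supports a Poincar\'e inequality and has Euclidean tangents of dimension $N$ almost everywhere is $N$-rectifiable, and that its measure is absolutely continuous with respect to $\mathcal{H}^N$. We assume no density bound, rate of convergence or curvature condition, and it is enough that the tangents be close to Euclidean. It follows that these spaces are exactly the rectifiable ones on which the Bourgain-Brezis-Mironescu formula holds with the Euclidean constant.
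\end{abstract}

\maketitle

\section{Motivations}

The formula of Bourgain, Brezis and Mironescu \cite{BBM} recovers the Sobolev energy of a function on $\R^N$ from its averaged difference quotients. On a metric measure space $(X,d,\nu)$ these are
\[
Q_{r,p}(f)=\frac1{r^p}\int_X\fint_{B(x,r)}|f(x)-f(y)|^p\,d\nu(y)\,d\nu(x),\qquad p\in(1,\infty).
\]
Suppose that $X$ is a \emph{PI space}, that is, complete, doubling and supporting a $(1,p)$-Poincar\'e inequality. Then quantities of this type characterise the Sobolev and BV spaces \cite{MMS,dMS}. An exact formula requires information on the geometry at small scales, and it was obtained by G\'orny.

\begin{theorem}[{\cite[Theorem 3.5]{Gor}}]\label{thm:gorny}
Let $X$ be a PI space whose measured Gromov-Hausdorff tangent at $\nu$-a.e.\ point is the Euclidean space $\R^N$ with the normalised Lebesgue measure. Then
\begin{equation}\label{eq:bbm}
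\lim_{r\to0}Q_{r,p}(f)=C_{p,N}\,\mathrm{Ch}_p(f)\qquad\text{for all }f\in W^{1,p}(X,d,\nu),
\end{equation}
where $\mathrm{Ch}_p$ is the Cheeger energy and $C_{p,N}$ is the mean of $|z_1|^p$ over the unit ball of $\R^N$.
\end{theorem}

See \cite{HP} for other kernels and tangents. The theorem leaves open which spaces satisfy its hypothesis, and whether the hypothesis is necessary. The examples in \cite{Gor} are all rectifiable, either because they are built on a manifold or because of a curvature bound \cite{MN}. The hypothesis itself gives no rate of convergence and does not compare $\nu(B(x,r))$ with $r^N$. In general, flat tangents do not imply rectifiability; see \cite[5.8--5.9]{Pre} and Example \ref{ex:snow}. Nor does the Poincar\'e inequality, even on a manifold, as the Heisenberg group and the examples of \cite{ELD} show.

The known criteria add a density assumption. Bate \cite{Bate} proved that a set of finite $\mathcal H^N$-measure and positive lower density is rectifiable if its tangents are $N$-dimensional normed spaces. David \cite{Dav} and Bate and Li \cite{BL} assume density bounds together with a differentiable structure of dimension $N$. Azzam \cite{Azz} treats Ahlfors regular subsets of Euclidean space. Density bounds also enter the recent results on spaces with synthetic Ricci bounds \cite{MMR,Li}. Under the hypothesis of Theorem \ref{thm:gorny}, Cheeger's theory \cite{Che} shows that the differentiable structure has dimension at most $N$. As far as we know, even equality was not known.

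We prove that no further assumption is needed, and that the result is stable. A point is \emph{$\delta$-flat} if all small balls centred at it are $\delta$-close to Euclidean ones in the measured Gromov-Hausdorff sense. An \emph{$\eta$-piece} is a compact set which embeds in $\R^N$ with relative distortion at most $\eta$, and on which $\nu(B(x,r))$ is comparable to $r^N$. Precise definitions are in Section \ref{sec:charts}.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1)$ there is $\delta>0$, depending only on $\eta$, $N$, $p$ and the doubling and Poincar\'e constants, with the following property. The set of $\delta$-flat points of a PI space is covered, up to a $\nu$-null set, by countably many $\eta$-pieces.

In particular, a PI space with Euclidean tangents of dimension $N$ at $\nu$-a.e.\ point is $N$-rectifiable, and $\nu\ll\mathcal H^N$.
\end{theorem}

This describes the class in Theorem \ref{thm:gorny} completely and leads to a converse.

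\begin{theorem}\label{thm:equiv}
For a PI space the following are equivalent:
\begin{enumerate}
\item $X$ has Euclidean tangents of dimension $N$ at $\nu$-a.e.\ point;
\item for every $\eta\in(0,1)$, countably many $\eta$-pieces cover $X$ up to a $\nu$-null set;
\item $X$ is $N$-rectifiable and \eqref{eq:bbm} holds;
\item $\nu$-a.e.\ point is $\delta$-flat, with $\delta$ given by Theorem \ref{thm:main} for $\eta=\frac12$, and \eqref{eq:bbm} holds.
\end{enumerate}
\end{theorem}

Condition (2) amounts to strong rectifiability, the setting in which Gigli and Tyulenev \cite{GT} construct the Korevaar-Schoen energy of maps into metric spaces. So their theory is available on every space covered by Theorem \ref{thm:gorny}.

The idea of the proof is as follows. To each nearly flat ball we attach a conductivity, the least energy needed to imitate a linear function. The Poincar\'e inequality keeps it away from zero. We choose a ball on which a convex functional of the conductivity is almost maximal, and build a chart on it by averaging $1$-Lipschitz functions over many directions. If the chart is distorted at a smaller scale, it must contract on average, by an amount $\Gamma$. The contraction lowers the conductivity, while the distortion $h$ can raise it by at most $C|h|^2$. The key point is that, in the mean, $|h|^2$ is an arbitrarily small fraction of $\Gamma$. By maximality, the chart is therefore not distorted.

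Several ingredients have known ancestors. The averaged chart is due to Burago and Ivanov \cite{BI1,BI2}. The conductivity is a version of the subadditive quantities of homogenisation \cite{DM}. Lemma \ref{lem:rigid} is a relative of the solenoidal injectivity of the X-ray transform \cite{Sha}. The control of the density is in the spirit of Allard's constancy lemma \cite{All} and of \cite{DR}.

Section \ref{sec:prelim} contains the definitions and two lemmas on Lipschitz maps in $\R^N$. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. In Section \ref{sec:comments} we prove Theorem \ref{thm:equiv}, give an application to CD spaces and discuss the assumptions.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, the Hilbert-Schmidt norm and the Lebesgue measure, and $\langle\cdot,\cdot\rangle$ for the scalar product of matrices. For a symmetric matrix $h$, we put $h(\xi,\zeta)=\xi\cdot h\zeta$. We set $B_R=B(0,R)\subset\R^N$, $\omega_N=|B_1|$ and $I=(-\frac12,\frac12)^N$, where $N\ge1$. The \emph{distortion} of a map $F$ on a set is the supremum of $\big||F(y)-F(z)|-d(y,z)\big|$ over pairs of points of that set.

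\subsection{PI spaces}
Let $\Lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$. A PI space is a complete separable metric measure space such that, for all balls and all Lipschitz functions $f$,
\begin{gather*}
0<\nu(B(x,2r))\le c_D\,\nu(B(x,r))<\infty,\\
\fint_{B(x,r)}\Big|f-\fint_{B(x,r)}f\,d\nu\Big|\,d\nu\le c_P\,r\Big(\fint_{B(x,\Lambda r)}(\Lip f)^p\,d\nu\Big)^{1/p}.
\end{gather*}
We call $N,p,c_D,c_P,\Lambda$ the \emph{data}. In a PI space closed balls are compact and the Lebesgue density theorem holds. Lipschitz functions with bounded support are dense in $W^{1,p}(X,d,\nu)$, and for them $\mathrm{Ch}_p(f)=\int_X(\Lip f)^p\,d\nu$; see \cite{Che,AGS}. These two facts on Sobolev spaces are used only in Section \ref{sec:comments}.

\subsection{Tangents and charts}\label{sec:charts}

\begin{definition}
A \emph{$\delta$-chart} of the ball $B(x,r)$ is a Borel map $\psi:B(x,r/\delta)\to\R^N$ such that $|\psi(x)|\le\delta$, the distortion of $r\psi$ is at most $\delta r$, and
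\[
\Big|\frac{\nu(\psi^{-1}(Q))}{\nu(B(x,r))}-\frac{|Q|}{\omega_N}\Big|\le\delta\qquad\text{for all cubes }Q\subset B_{1/(2\delta)}.
\]
A point $x$ is \emph{$\delta$-flat} if $B(x,r)$ has a $\delta$-chart for all sufficiently small $r$.
\end{definition}

Thus $X$ has a Euclidean tangent of dimension $N$ at $x$, in the sense of Theorem \ref{thm:gorny}, exactly when $x$ is $\delta$-flat for every $\delta>0$.

Let $\psi_j$ be $\delta_j$-charts of balls $B(x_j,r_j)$, possibly in different spaces, with $\delta_j\to0$. The normalised image measures converge weakly to the normalised Lebesgue measure, so the images of $\psi_j$ become dense in $\R^N$. Bounded translations and dilations of $\psi_j$, suitably restricted, are $o(1)$-charts of nearby balls of comparable size. If $f_j$ are $\ell$-Lipschitz functions, then by the Arzel\`a-Ascoli argument there are a subsequence and an $\ell$-Lipschitz function $\bar f$ on $\R^N$ such that
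\[
\frac{f_j-f_j(x_j)}{r_j}-\bar f\circ\psi_j\to0\qquad\text{uniformly on }B(x_j,Rr_j)\text{ for every }R.
\]
We call $\bar f$ a \emph{blow-up} of $f_j$.

\begin{definition}
A compact set $F\subset X$ is an \emph{$\eta$-piece} if there are $\Phi:F\to\R^N$ and $c,r_0>0$ such that, for $x,y\in F$ and $r<r_0$,
\[
\big||\Phi(x)-\Phi(y)|-d(x,y)\big|\le\eta\,d(x,y),\qquad c\le r^{-N}\nu(B(x,r))\le3c.
\]
The space is \emph{$N$-rectifiable} if it is covered, up to a $\nu$-null set, by countably many compact sets which are bi-Lipschitz to subsets of $\R^N$ and on which $\nu\ll\mathcal H^N$.
\end{definition}

By the standard density theorems, $\nu$ and $\mathcal H^N$ are comparable on a piece. So the second part of Theorem \ref{thm:main} follows from the first.

\subsection{Lipschitz maps in $\R^N$}

\begin{lemma}\label{lem:diff}
Given $\ell,\eps>0$ and an integer $k_1\ge N$, there is $k_2$ with the following property. For every $\ell$-Lipschitz map $F:B_2\to\R^N$ there is $k\in[k_1,k_2]$ such that, among the dyadic cubes $Q$ of side $2^{-k}$ which meet $B_1$, all but a family of total measure less than $\eps$ satisfy
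\[
\inf_{c\in\R^N}\ \sup_{y\in Q}\Big|F(y)-c-\Big(\fint_QDF\Big)y\Big|<\eps\,2^{-k}.
\]
\end{lemma}

\begin{proof}
For a fixed $F$ this holds for all large $k$, by the theorems of Rademacher and Lebesgue. For a fixed $k$ the property is open under uniform convergence, because $\int_QDF$ is a boundary integral. The class of maps is compact modulo constants, so finitely many values of $k$ suffice.
\end{proof}

\begin{lemma}\label{lem:corrector}
Let $M$ be a positive definite matrix. Let $g_j$ vanish outside $I$, with $|g_j|\le2$ and $g_j\rightharpoonup0$ in $L^2$. Along a subsequence there are $C$-Lipschitz maps $Y_j:\R^N\to\R^N$, tending to zero locally uniformly, such that
\[
\int_I(1+g_j)\langle M,DY_j\rangle\ge\tfrac12\|g_j\|_2^2-o(1),\qquad\int_I|DY_j|^2\le C\|g_j\|_2^2+o(1).
\]
Here $C$ depends only on $N$ and $M$.
\end{lemma}

\begin{proof}
Let $Y_j^0$ be $M^{-1}$ times the gradient of the Newtonian potential of $g_j$. Then $\langle M,DY_j^0\rangle=g_j$ and $\|DY_j^0\|_2\le C\|g_j\|_2$. For $T>0$, Lipschitz truncation \cite[Section 6.6]{EG} gives a $CT$-Lipschitz map $Y_j^1$ which equals $Y_j^0$ outside a set of measure at most $CT^{-2}\|g_j\|_2^2$. Hence
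\[
\|DY_j^1\|_2\le C\|g_j\|_2,\qquad\|DY_j^1-DY_j^0\|_1\le CT^{-1}\|g_j\|_2^2.
\]
For $T=T(N,M)$ large we get $\int g_j\langle M,DY_j^1\rangle\ge\frac12\|g_j\|_2^2$.

Pass to a subsequence along which $\|g_j\|_2$ converges and $Y_j^1-Y_j^1(0)\to Y$ locally uniformly, and put $Y_j=Y_j^1-Y_j^1(0)-Y$. The claim follows, since $\|DY\|_2\le C\lim\|g_j\|_2$, $\int g_j\langle M,DY\rangle\to0$ and $\int_IDY_j\to0$.
\end{proof}

\section{Rectifiability}\label{sec:main}

Throughout this section we suppose that Theorem \ref{thm:main} fails for some data and some $\eta_0\in(0,1)$. Then for every $n$ there are a PI space $X_n$ with these data and a compact set $K_n\subset X_n$ of positive measure such that:
\begin{enumerate}
\item[(H1)] every $\eta_0$-piece meets $K_n$ in a null set;
\item[(H2)] $K_n$ lies in the closure of the set of points $x$ for which $B(x,r)$ has a $\frac1n$-chart for all $r\le1$.
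\end{enumerate}
Indeed, take a counterexample for $\delta=\frac1n$, and a countable union $S$ of $\eta_0$-pieces which contains every $\eta_0$-piece up to a null set. Let $E_k$ be the set of points at which the charts exist for all $r\le\frac1k$. For some $k$ the set $\overline{E_k}\setminus S$ has positive measure. Choose $K_n$ inside it and multiply the metric by $k$.

A sequence of balls $B(x_j,r_j)\subset X_{n_j}$ is \emph{regular} if $n_j\to\infty$, $r_j\to0$ and
\[
\frac{\nu(B(x_j,Rr_j)\setminus K_{n_j})}{\nu(B(x_j,r_j))}\to0\qquad\text{for every }R.
\]
Regular sequences exist by the density theorem. For such a sequence, doubling gives $d(x_j,K_{n_j})=o(r_j)$, so by (H2) the balls have $o(1)$-charts. A \emph{frame} is a regular sequence together with a choice of $o(1)$-charts.

The symbol $o(1)$ refers to $j\to\infty$, and it is always uniform with respect to the points, balls and cubes under consideration. Such uniform statements are proved by selecting one object for each $j$ and passing to a subsequence.

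\subsection{Conductivity}

For a ball $B(x,r)$ with a chart $\psi$, and for $\eps\in(0,1]$ and $\xi\in\R^N$, define
\[
W^\eps(\xi)=\inf_{f\text{ Lipschitz}}\ \fint_{\psi^{-1}(I)}\Big((\Lip f)^p+\eps^{-p}\big|r^{-1}f-\xi\cdot\psi\big|^p\Big)\,d\nu .
\]
Note that $(W^\eps)^{1/p}$ is a seminorm. The next lemma is the only place in this section where the Poincar\'e inequality is used.

\begin{lemma}\label{lem:bounds}
There is $a>0$, depending only on the data, such that for every frame and every $\eps\in(0,1]$ the functions $W_j^\eps$ subconverge locally uniformly, and every limit satisfies $a|\xi|^p\le W(\xi)\le|\xi|^p$.
\end{lemma}

\begin{proof}
The function
\begin{equation}\label{eq:mcshane}
f(y)=\inf_z\big(r_j\,\xi\cdot\psi_j(z)+|\xi|\,d(y,z)\big)
\end{equation}
is $|\xi|$-Lipschitz, and $r_j^{-1}f-\xi\cdot\psi_j\to0$ uniformly on the domain of $\psi_j$. This gives the upper bound, and hence compactness.

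The mean oscillation of $\xi\cdot\psi_j$ on $B(x_j,r_j/(4\Lambda))$ converges to $c(N)|\xi|/\Lambda$, with $c(N)>0$. Also $B(x_j,r_j/4)\subset\psi_j^{-1}(I)$ for large $j$. Applying the Poincar\'e inequality to a competitor $f$, we bound this oscillation by $C(1+\eps)W_j^\eps(\xi)^{1/p}$.
\end{proof}

Let $\mathcal W$ be the closure of the set of all these limits, over all frames and all $\eps$. It is a compact set of even, convex, $p$-homogeneous functions. Let $\gamma$ be the standard Gaussian measure on $\R^N$, and set
\[
\Psi(W)=\int W^2\,d\gamma,\qquad M(W)=\frac12\int W(\xi)^2(\xi\otimes\xi-\Id)\,d\gamma(\xi).
\]
Fix a maximiser $W_*$ of $\Psi$ on $\mathcal W$, and put $\Psi_*=\Psi(W_*)$ and $M=M(W_*)$. From now on, $C$, $C_0$ and $C_1$ denote constants which depend only on the data and on $W_*$.

\begin{lemma}\label{lem:gauss}
The matrix $M$ is positive definite. There is $C_0$ with the following property. If $W$ is continuous, $0\le W(\xi)\le2|\xi|^p$, and $h=AA^T-\Id$ satisfies $|h|\le\frac14$, then
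\[
2\int W(A^T\xi)\,W_*(\xi)\,d\gamma\le\Psi(W)+\Psi_*+J(A),\qquad\text{where }J(A):=\langle M,h\rangle+C_0|h|^2.
\]
The function $J$ is convex in a neighbourhood of $\Id$.
\end{lemma}

\begin{proof}
For a unit vector $e$, let $\varphi(t)$ be the Gaussian average of $W_*^2$ over $te+e^\perp$. The function $\varphi$ is even, convex and unbounded. Hence
\[
2M(e,e)=\int_\R(\varphi(t)-\varphi(1))(t^2-1)\,d\gamma(t)>0.
\]
Put $\widetilde W=W\circ A^T$. A change of variables and a Taylor expansion give
\[
\Psi(W)=\int\widetilde W^2\det(\Id+h)^{1/2}e^{-h(\xi,\xi)/2}\,d\gamma=\Psi(\widetilde W)-\langle M(\widetilde W),h\rangle+O(|h|^2).
\]
Let $\Delta=\|\widetilde W-W_*\|_{L^2(\gamma)}$. Then $|M(\widetilde W)-M|\le C\Delta$, and so
\[
2\int\widetilde WW_*\,d\gamma=\Psi(\widetilde W)+\Psi_*-\Delta^2\le\Psi(W)+\Psi_*+\langle M,h\rangle+C|h|\Delta-\Delta^2+C|h|^2.
\]
Young's inequality gives the estimate. Finally, the second derivative of $J$ in a direction $B$ is at least $2\langle M,BB^T\rangle-4C_0|h||B|^2$, which is nonnegative for small $h$.
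\end{proof}

Given $\kappa>0$, choose a frame $(B(x_j,r_j),\psi_j)$ and $\eps_0\in(0,1]$ such that
\begin{equation}\label{eq:top}
W_j^{\eps_0}\to W_0,\qquad2\int W_0W_*\,d\gamma\ge2\Psi_*-\kappa.
\end{equation}
We call it the \emph{top frame}. We rescale the metrics and measures so that $r_j=1$ and $\nu(B(x_j,1))=\omega_N$, and write $X$, $K$, $\psi$ and $D=\psi^{-1}(I)$ without the index $j$. Thus $\nu(D)\to1$. Regularity of a sequence of balls is still understood in the original metrics.

\begin{proposition}\label{prop:extremal}
Fix $\eps\in(0,1)$. Let $G:X\to\R^N$ be $C$-Lipschitz maps with $G-\psi\to0$ uniformly on $D$. Suppose that for each $j$ we are given finitely many balls $B(y_i,t_i)$ with charts $\phi_i$, matrices $A_i$ and vectors $c_i$ such that:
\begin{enumerate}
\item $\max_it_i\to0$, and selecting one ball for each $j$ always gives a frame;
\item the sets $D_i=\phi_i^{-1}(I)$ are disjoint, and $\nu(D\,\triangle\bigcup_iD_i)\le C\eps+o(1)$;
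\item $|G-c_i-t_iA_i\phi_i|\le2\eps t_i$ on $D_i$, and $|A_iA_i^T-\Id|\le\frac14$.
\end{enumerate}
Then $\sum_i\nu(D_i)J(A_i)\ge-\kappa-C\eps^{1/(2p)}-o(1)$.
\end{proposition}

\begin{proof}
Let $W_i$ be the conductivity of the $i$-th ball with parameter $\eps$. By (1), for large $j$ we have $W_i(\xi)\le2|\xi|^p$ and $\Psi(W_i)\le\Psi_*+o(1)$.

Fix a unit vector $\xi$. Take an almost optimal function for $W_i(A_i^T\xi)$ and add the constant $\xi\cdot c_i$. By (3) we obtain a Lipschitz function $f_i$ with
\[
\fint_{D_i}(\Lip f_i)^p\,d\nu\le W_i(A_i^T\xi)+\eps,\qquad\fint_{D_i}|f_i-\xi\cdot G|^p\,d\nu\le C(\eps t_i)^p.
\]
Set
\[
\chi_i=\Big(1-\frac{4}{\sqrt\eps\,t_i}\,d\big(\cdot,\phi_i^{-1}((1-\sqrt\eps)I)\big)\Big)_+,\qquad f=\xi\cdot G+\sum_i\chi_i\,(f_i-\xi\cdot G).
\]
For large $j$ the support of $\chi_i$ lies in $D_i$, and $\nu(D_i\cap\{\chi_i<1\})\le C\sqrt\eps\,\nu(D_i)$. On $D_i$,
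\[
\Lip f\le\Lip f_i+C(1-\chi_i)+\frac{4}{\sqrt\eps\,t_i}|f_i-\xi\cdot G|.
\]
Therefore $\fint_{D_i}(\Lip f)^p\,d\nu\le W_i(A_i^T\xi)+C\eps^{1/(2p)}$. Outside $\bigcup_iD_i$ we have $\Lip f\le C$. Moreover $f-\xi\cdot\psi\to0$ in $L^p(D)$, because $\max_it_i\to0$. Using $f$ as a competitor for the top frame, and then homogeneity, we get
\[
W_0(\xi)\le\sum_i\nu(D_i)\,W_i(A_i^T\xi)+\big(C\eps^{1/(2p)}+o(1)\big)|\xi|^p\qquad\text{for all }\xi\in\R^N.
\]
Multiply by $2W_*(\xi)$ and integrate against $\gamma$. By \eqref{eq:top} and Lemma \ref{lem:gauss},
\[
2\Psi_*-\kappa\le\sum_i\nu(D_i)\big(2\Psi_*+J(A_i)\big)+C\eps^{1/(2p)}+o(1).
\]
Since $\sum_i\nu(D_i)\le1+C\eps+o(1)$, the claim follows.
\end{proof}

\subsection{Averaging over directions}

A \emph{system of directions} is a finite set $\Xi\subset S^{N-1}$ with weights $\alpha_\xi>0$ such that $\sum_\xi\alpha_\xi\,\xi\otimes\xi=M$. For a family $w=(w_\xi)_{\xi\in\Xi}$ of numbers or vectors, write $\|w\|^2=\sum_\xi\alpha_\xi|w_\xi|^2$. For $U=(u_\xi)\in\R^\Xi$, define
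\[
\pi U=M^{-1}\sum_\xi\alpha_\xi u_\xi\,\xi\in\R^N,\qquad(\pi^\perp U)_\xi=u_\xi-\xi\cdot\pi U .
\]
If $u_\xi=\xi\cdot z$, then $\pi U=z$. Hence $\pi\pi^\perp=0$. Since $\sum_\xi\alpha_\xi=\tr M$, we have $|\pi U|\le C\max_\xi|u_\xi|$, with $C$ independent of $\Xi$. Constants which also depend on the system are denoted by $C_\Xi$.

\begin{lemma}\label{lem:rigid}
For every $\tau>0$ there is a system of directions with the following property. For all symmetric matrices $h$, unit vectors $k$ and $w\in\R^\Xi$ with $\pi w=0$,
\begin{equation}\label{eq:symbol}
|h|^2\le\tau\|w\|^2+C_\Xi\sum_\xi\alpha_\xi\big|h(\xi,\xi)+2(k\cdot\xi)w_\xi\big|^2.
\end{equation}
Consequently, for every symmetric matrix field $h\in L^2(\R^N)$ and every compactly supported Lipschitz map $w:\R^N\to\R^\Xi$ with $\pi w=0$,
\begin{equation}\label{eq:fourier}
\int|h|^2\le\tau\int\|\nabla w\|^2+C_\Xi\int\sum_\xi\alpha_\xi\big|h(\xi,\xi)+2\,\xi\cdot\nabla w_\xi\big|^2.
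\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma_M$ be the centred Gaussian measure with covariance $M$, and let $\alpha$ be the image of $|y|^2\gamma_M$ under $y\mapsto y/|y|$. Then $\alpha$ has a positive continuous density on the sphere, and $\int\xi\otimes\xi\,d\alpha=M$. There are systems of directions whose weight measures $\alpha_n$ converge weakly to $\alpha$. To construct them, approximate $\alpha$ by finitely supported measures, multiply these by factors slightly smaller than one, and restore the second moment by small atoms at the eigenvectors of the remainder.

Suppose that for every $n$ the inequality \eqref{eq:symbol} fails with any constant. By compactness there are $h_n,k_n,w_n$ with
\[
|h_n|=1,\qquad\|w_n\|^2\le1/\tau,\qquad\pi w_n=0,\qquad h_n(\xi,\xi)=-2(k_n\cdot\xi)(w_n)_\xi .
\]
Along a subsequence $h_n\to h$, $k_n\to k$ and $w_n\alpha_n\rightharpoonup w\alpha$, where $w\in L^2(\alpha)$. In the limit
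\[
\int w(\xi)\,\xi\,d\alpha=0,\qquad w(\xi)=-\frac{h(\xi,\xi)}{2\,k\cdot\xi}\quad\text{for $\alpha$-a.e. }\xi.
\]
The quotient is square integrable only if the quadratic form $h$ vanishes on $k^\perp$. In that case it is divisible by $k\cdot\xi$, so $w(\xi)=v\cdot\xi$ for some vector $v$. Now $0=\int w(\xi)\xi\,d\alpha=Mv$. Hence $v=0$ and $h=0$, which contradicts $|h|=1$.

To obtain \eqref{eq:fourier}, apply \eqref{eq:symbol} at each frequency $\zeta\ne0$ to the real and imaginary parts of $\hat h(\zeta)$ and $2\pi i|\zeta|\hat w(\zeta)$, with $k=\zeta/|\zeta|$. Then use Plancherel's theorem.
\end{proof}

Suppose that vectors $a_\xi\in\R^N$ with $|a_\xi|\le1$ are given for $\xi\in\Xi$. They will be the gradients of the components of a map into $\R^\Xi$. Define
\begin{equation}\label{eq:fields}
\begin{gathered}
A=M^{-1}\sum_\xi\alpha_\xi\,\xi\,a_\xi^T,\qquad h=AA^T-\Id,\qquad q_\xi=a_\xi-A^T\xi,\\
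\Gamma=\sum_\xi\alpha_\xi(1-|a_\xi|^2)+\|q\|^2\ge0.
\end{gathered}
\end{equation}
Then $A$ is the derivative of the composition of the map with $\pi$, and $q_\xi$ are the gradients of the components of its composition with $\pi^\perp$. Since $\sum_\xi\alpha_\xi\,\xi\,q_\xi^T=0$, we have $\|a\|^2=\langle M,\Id+h\rangle+\|q\|^2$. This means that
\begin{equation}\label{eq:gain}
\langle M,h\rangle=-\Gamma.
\end{equation}
If $|h|\le\frac14$, put $b_\xi=(A^T)^{-1}q_\xi$. Expanding $|a_\xi|^2=|A^T(\xi+b_\xi)|^2$ gives
\[
h(\xi,\xi)+2\,\xi\cdot b_\xi=-(1-|a_\xi|^2)-|q_\xi|^2-2h(\xi,b_\xi).
\]
As $\Gamma\le C|h|$ by \eqref{eq:gain}, it follows that
\begin{equation}\label{eq:eikonal}
\|b\|^2\le2\Gamma,\qquad\sum_\xi\alpha_\xi\big|h(\xi,\xi)+2\,\xi\cdot b_\xi\big|^2\le C_\Xi\,|h|\,\Gamma.
\end{equation}

\subsection{Euclidean models}

The parameters are fixed in the following order. The number $\tau$ depends only on the data and $W_*$; it is specified in the proof of Proposition \ref{prop:energy}. Lemma \ref{lem:rigid} then gives $\Xi$. Next, $\theta>0$ is taken small in terms of $\tau$, $C$ and $C_\Xi$. Then we choose $\eta\in(0,\min\{\eta_0,\frac1{10}\})$ so small that the following holds.
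\begin{enumerate}
\item[(R)] Let $\bar u_\xi$ be $1$-Lipschitz on $\overline B_{20}$ with $\bar u_\xi(0)=0$, and let $\bar U=(\bar u_\xi)$. If $\pi\bar U$ has distortion at most $20\eta$, then there is an orthogonal matrix $O$ with $|\bar u_\xi(y)-\xi\cdot Oy|\le\theta$ for all $y$ and $\xi$.
\end{enumerate}
Such an $\eta$ exists by compactness. Indeed, if the distortion is zero, then $\pi\bar U$ is a linear isometry $O$. So $h=0$, hence $\Gamma=0$ by \eqref{eq:gain}, and $\nabla\bar u_\xi=O^T\xi$. The number $\kappa$, and with it the top frame, is chosen last.

Uniform closeness to a linear function does not control the gradient pointwise. We correct this with a Hopf-Lax formula, which preserves the Lipschitz bound. A \emph{model} is a pair $(\bar U,\bar s)$ of maps on $\overline B_{20}$ such that each $\bar u_\xi$ is $1$-Lipschitz with $|\bar u_\xi(y)-\xi\cdot y|\le\theta$, and $\bar s$ is $\frac1{100}$-Lipschitz with $\bar s(0)=1$. For $x\in B_{10}$, set
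\begin{equation}\label{eq:hl}
\bar v_\xi(x)=\min_{y\in\overline B_{20}}\Big(\bar u_\xi(y)+\frac{\bar s(y)^2+|x-y|^2}{2\bar s(y)}\Big),\qquad\bar V=(\bar v_\xi).
\end{equation}

\begin{lemma}\label{lem:model}
For every model the following hold.
\begin{enumerate}
\item We have $|\bar v_\xi-\bar u_\xi|\le2\theta$, the function $\bar v_\xi(x)-|x|^2$ is concave, and almost everywhere $|\nabla\bar v_\xi|\le1$ and $|\nabla\bar v_\xi-\xi|\le3\sqrt\theta$. In particular $|D(\pi\bar V)-\Id|\le C\sqrt\theta$.
\item Let $\bar\Gamma$ be given by \eqref{eq:fields} with $a_\xi=\nabla\bar v_\xi$. If $\pi\bar U$ has distortion at least $\eta/2$ on $\overline B_1$, then $\int_{B_3}\bar\Gamma\ge c_*$, where $c_*>0$ depends only on $\Xi$, $\theta$ and $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Note that $\frac45\le\bar s\le\frac65$, which gives the concavity. The fraction in \eqref{eq:hl} is at least $|x-y|$, with equality only if $|x-y|=\bar s(y)$. So $\bar v_\xi\ge\bar u_\xi$. By the contraction principle there is $y_0$ with $x=y_0+\bar s(y_0)\xi$. Testing with $y_0$ gives $\bar v_\xi(x)\le\xi\cdot x+\theta$, and the first claim follows.

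Let $\bar v_\xi$ be differentiable at $x$, and let $y$ be a minimiser. Then
\begin{equation}\label{eq:foot}
\nabla\bar v_\xi(x)=\frac{x-y}{\bar s(y)}.
\end{equation}
If $|x-y|>\bar s(y)$, there is a point $y'$ on the segment $[y,x]$ with $|x-y'|=\bar s(y')$. The value at $y'$ is $\bar u_\xi(y')+|x-y'|\le\bar u_\xi(y)+|x-y|$, which is smaller than the value at $y$. Hence $|\nabla\bar v_\xi(x)|\le1$. Finally,
\[
\xi\cdot x+\theta\ge\bar v_\xi(x)\ge\xi\cdot x-\theta+\frac{|x-y-\bar s(y)\xi|^2}{2\bar s(y)},
\]
so $|\nabla\bar v_\xi(x)-\xi|^2\le5\theta$.

(2) The models in question form a compact set under uniform convergence. By semiconcavity, uniform convergence of $\bar v_\xi$ implies convergence of the gradients almost everywhere. So it suffices to exclude that $\bar\Gamma=0$ a.e.\ in $B_3$.

In that case $q=0$ and $h(\xi,\xi)=0$ for all $\xi\in\Xi$. By \eqref{eq:symbol} with $w=0$, we get $h=0$. Thus $D(\pi\bar V)\in SO(N)$ a.e.\ in $B_3$, and by Liouville's theorem for Lipschitz maps \cite{Res} this derivative is constant. So each $\bar v_\xi$ is affine on $B_3$, with a unit gradient $e_\xi$. Given $y\in\overline B_1$, put $x=y+\bar s(y)e_\xi\in B_3$. The map $y\mapsto y+\bar s(y)e_\xi$ is injective, so by \eqref{eq:foot} the minimiser at $x$ is $y$. Therefore
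\[
\bar u_\xi(y)=\bar v_\xi(x)-\bar s(y)=\bar v_\xi(y).
\]
Hence $\pi\bar U=\pi\bar V$ is an isometry on $\overline B_1$, a contradiction.
\end{proof}

\subsection{A stopping time}

We return to the top frame. For $\xi\in\Xi$, let $u_\xi$ be the $1$-Lipschitz function \eqref{eq:mcshane}, and put $U=(u_\xi)$. Then $\pi U-\psi\to0$ and $\pi^\perp U\to0$ uniformly on balls of fixed radius centred at $x_j$. Let $Z$ be the closed ball of radius $N+1$ centred at $x_j$, and let $\beta_j^2=\nu(B(x_j,N+3)\setminus K)$, so that $\beta_j\to0$.

A pair $(y,t)\in Z\times(0,1]$ is \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(K)] $\nu(B(y,t)\setminus K)>\beta_j\,\nu(B(y,t))$;
\item[(G)] the distortion of $\pi U$ on $B(y,t)$ exceeds $\eta t$;
\item[(D)] $\nu(B(y,t))/(\omega_Nt^N)\notin[\frac12,\frac32]$.
\end{enumerate}
For a fixed $t_0>0$ and large $j$, no pair with $t\ge t_0$ is bad. So the $\frac1{100}$-Lipschitz function
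\[
s_0(x)=\sup\Big(\{0\}\cup\big\{t-\tfrac1{100}d(x,y):(y,t)\text{ is bad}\big\}\Big)
\]
tends to zero uniformly. If $x\in Z$ and $t>s_0(x)$, then $(x,t)$ is not bad.

For large $j$, the set $Z\cap\{s_0=0\}$ lies in $K$, because $K$ is closed and (K) never holds at its points. Its compact subsets of diameter less than one are $\eta$-pieces, because (G) and (D) never hold. By (H1) it is a null set. So we can choose $\sigma_j>0$ with
\begin{equation}\label{eq:null}
\sigma_j\to0,\qquad\nu(Z\cap\{s_0\le2\sigma_j\})\to0.
\end{equation}
Set $s=\max\{s_0,\sigma_j\}$ and
\[
v_\xi(x)=\min_{y\in X}\Big(u_\xi(y)+\frac{s(y)^2+d(x,y)^2}{2s(y)}\Big),\qquad V=(v_\xi),\qquad\Phi=\pi V.
\]
Clearly $u_\xi\le v_\xi\le u_\xi+s/2$. A minimiser $y$ therefore satisfies $(d(x,y)-s(y))^2\le s(x)s(y)$, which implies
\begin{equation}\label{eq:near}
d(x,y)\le3s(x).
\end{equation}
It follows that $v_\xi(x')-v_\xi(x)\le4d(x,x')$. Indeed, if $d(x,x')\le s(x)$, use $y$ as a competitor at $x'$; otherwise use $u_\xi\le v_\xi\le u_\xi+s/2$. Thus $\Phi$ is $C$-Lipschitz, and $\Phi-\psi\to0$ and $\pi^\perp V\to0$ uniformly on $Z$.

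\begin{lemma}\label{lem:local}
For large $j$ the following hold.
\begin{enumerate}
\item Every sequence of balls $B(x,t)$ with $x\in Z$ and $s(x)\le t\to0$ is regular. For each $x\in Z$ there are an $o(1)$-chart $\phi_x$ of $B(x,s(x))$ and a model such that
\[
V=U(x)+s(x)\,\bar V\circ\phi_x+o(s(x))\qquad\text{on }B(x,9s(x)).
\]
Moreover, $|\Phi(x)-\pi U(x)|\le C\theta s(x)$ and $\varrho(x):=\nu(B(x,s(x)))/(\omega_Ns(x)^N)\in[\frac13,2]$.
\item For $x,x'\in Z$ we have $d(x,x')\le2|\Phi(x)-\Phi(x')|+o(s(x))$.
\item For every $z\in\overline I$ there is $x(z)\in Z$ with $|\Phi(x(z))-z|=o(s(x(z)))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a fixed $R>1$ the pair $(x,Rt)$ is not bad, and this gives regularity. Blow up $U$ along the balls $B(x,s(x))$, and let $\bar s$ be the limit of $s/s(x)$. Since $(x,20s(x))$ is not bad, (R) shows that $(\bar U,\bar s)$ is a model after a rotation of the charts. By \eqref{eq:near}, the formula for $v_\xi$ passes to the limit and becomes \eqref{eq:hl}. The bound on $\Phi-\pi U$ follows from Lemma \ref{lem:model}(1). The bound on $\varrho$ holds because $(x,2s(x))$ is not bad and the limit measure is the Lebesgue measure.

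(2) Let $t=d(x,x')$. If $t\le s(x)$, use (1) and the bound $|D(\pi\bar V)-\Id|\le C\sqrt\theta$. If $s(x)<t\le\frac12$, then $(x,2t)$ is not bad, so $|\Phi(x)-\Phi(x')|\ge(1-2\eta-C\theta)t\ge t/2$. If $t>\frac12$, use $\Phi-\psi\to0$.

(3) Let $x$ minimise $t=|\Phi(x)-z|$ over $Z$. Then $t\to0$ and $d(x,x_j)\le\sqrt N/2+o(1)$, so a ball of fixed radius around $x$ lies in $Z$.

Suppose that $t\le s(x)$. The set $\pi\bar V(B_2)$ contains the closed unit ball centred at $\pi\bar V(0)$. By (1) there is $x'\in Z$ with $|\Phi(x')-z|=o(s(x))$, and so $t=o(s(x))$.

Suppose that $t>s(x)$ along a subsequence. Blow up $U$ along $B(x,t)$ and apply (R). We find $x'\in B(x,2t)$ such that $\pi U(x')-\pi U(x)$ differs from $z-\Phi(x)$ by at most $C\theta t$. By (1), $|\Phi(x')-z|\le C\theta t<t$, which contradicts minimality.
\end{proof}

We now transfer the models to the cube $I$. Put $\ell(z)=s(x(z))$. By Lemma \ref{lem:local},
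\[
|\ell(z)-\ell(z')|\le\tfrac1{50}|z-z'|+o(\ell(z)+\ell(z')).
\]
Consider the maximal dyadic subcubes $L$ of $I$ with $\diam L\le\ell(z_L)$, where $z_L$ is the centre of $L$. They form a finite partition of $I$, because $\ell\ge\sigma_j$. Write $y_L=x(z_L)$ and $t_L=s(y_L)$. By maximality, $t_L/3\le\diam L\le t_L$. Let $\phi_L$ and $\bar V_L$ be the chart and the model map at $y_L$, and define
\[
\Theta_L=z_L+t_L\big(\pi\bar V_L-\pi\bar V_L(0)\big),\qquad\Omega_L=\Theta_L^{-1}(L)\subset B_1.
\]
The map $\Theta_L/t_L$ is bi-Lipschitz on $B_{10}$ with constants close to one, and $\Theta_L(\Omega_L)=L$. Moreover,
\begin{equation}\label{eq:theta}
\Phi=\Theta_L\circ\phi_L+o(t_L)\qquad\text{on }B(y_L,9t_L).
\end{equation}
On $L$, put $a_\xi=(\nabla\bar v_{L,\xi})\circ\Theta_L^{-1}$, and define $A,h,\Gamma,b$ as in \eqref{eq:fields} and \eqref{eq:eikonal}. Put also
\[
\rho=\frac{\varrho(y_L)}{\det A}\in[\tfrac14,3],\qquad g=\rho-1.
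\]
These functions are defined a.e.\ on $I$, and $|A-\Id|\le C\sqrt\theta$. We extend $h$ and $g$ by zero outside $I$.

By Lemma \ref{lem:local}(2), the set $Z\cap\Phi^{-1}(L)$ lies in $B(y_L,2t_L)$. So \eqref{eq:theta} and a change of variables give
\[
\nu(Z\cap\Phi^{-1}(L))=\varrho(y_L)\,t_L^N|\Omega_L|+o(t_L^N)=\int_L\rho+o(|L|).
\]
The image of $\nu|_Z$ under $\Phi$ converges to the Lebesgue measure near $\overline I$, and the cubes shrink. Hence
\begin{equation}\label{eq:weak}
g\rightharpoonup0\qquad\text{in }L^2.
\end{equation}

\subsection{The main estimate}

\begin{lemma}\label{lem:small}
We have $\int_I|h|^2\le3\tau\int_I\Gamma+o(1)$.
\end{lemma}

\begin{proof}
On each cube $L$ consider the Lipschitz map
\[
w_L=\pi^\perp U(y_L)+t_L\,\pi^\perp\bar V_L\circ\Theta_L^{-1}.
\]
It satisfies $\pi w_L=0$ and $\nabla w_{L,\xi}=b_\xi$. To join these maps, define on $\R^N$
\[
w^0_\xi(z)=\min_{x\in Z}\big((\pi^\perp V)_\xi(x)+C|\Phi(x)-z|\big),
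\]
where $C$ is at least twice the Lipschitz constant of $(\pi^\perp V)_\xi$. By Lemma \ref{lem:local}(2), we have $w^0\circ\Phi=\pi^\perp V+o(s)$ on $Z$. By Lemma \ref{lem:local}(1),(3) and \eqref{eq:theta}, there are numbers $\eps_j\to0$ such that $|w^0|\le\eps_j$ on $I$ and $|w^0-w_L|\le\eps_jt_L$ on $L$.

Let $\chi_L$ be a cut-off function supported in $L$ which equals one outside a boundary layer of width $\sqrt{\eps_j}\,t_L$, with $|\nabla\chi_L|\le C/(\sqrt{\eps_j}\,t_L)$. Let $\chi$ be a similar function for $I$, with a layer of width $\sqrt{\eps_j}$. The maps
\[
w=\chi\,\pi^\perp\Big(w^0+\sum_L\chi_L(w_L-w^0)\Big)
\]
are uniformly Lipschitz and supported in $\overline I$. They satisfy $\pi w=0$, and $\nabla w=b$ on $I$ outside a set of measure $o(1)$. By \eqref{eq:fourier} and \eqref{eq:eikonal},
\[
\int_I|h|^2\le\big(2\tau+C_\Xi\sqrt\theta\big)\int_I\Gamma+o(1).
\]
The claim follows from the choice of $\theta$.
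\end{proof}

\begin{proposition}\label{prop:energy}
Along a subsequence, $\int_I(\Gamma+g^2)\le C\kappa+o(1)$.
\end{proposition}

\begin{proof}
By \eqref{eq:weak}, Lemma \ref{lem:corrector} applies to $g$ and gives maps $Y$. For a small constant $\lambda>0$, put
\[
G=\Phi-\lambda Y\circ\Phi,\qquad G_L=t_L^{-1}\big(\Theta_L-\lambda Y\circ\Theta_L\big),\qquad A'=(\Id-\lambda DY)A.
\]
The maps $G$ and $G_L$ are $C$-Lipschitz, and $G-\psi\to0$ uniformly on $D$. By \eqref{eq:theta}, $G=t_LG_L\circ\phi_L+o(t_L)$ on $B(y_L,9t_L)$. Also $DG_L=A'\circ\Theta_L$ a.e.\ on $\Omega_L$. We take $\lambda$ and $\theta$ so small that $A'$ stays in a ball around $\Id$ on which $J$ is convex and $|A'A'^T-\Id|\le\frac14$. We claim that
\begin{equation}\label{eq:claim}
\int_I\rho\,J(A')\ge-\kappa-o(1).
\end{equation}

Fix $\eps\in(0,1)$, and apply Lemma \ref{lem:diff} to each $G_L$, with $2^{-k_1}\le\eps$. This gives a generation $k=k(L)\le k_2$. Keep the cubes $Q$ of this generation which satisfy the estimate of that lemma and have distance at least $2^{-k}$ from the complement of $\Omega_L$. Since $\Theta_L/t_L$ is bi-Lipschitz, they cover $\Omega_L$ up to a set of measure $C\eps$.

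To such a cube, with centre $c_Q$, we associate the map $\phi_Q=2^k(\phi_L-c_Q)$, the radius $t_Q=2^{-k}t_L$ and the matrix $A_Q=\fint_QDG_L$. The map $\phi_Q$ is an $o(1)$-chart of a ball of radius $t_Q$. Since $k\le k_2$, these balls satisfy assumption (1) of Proposition \ref{prop:extremal}. Assumption (3) holds for large $j$ by the choice of the cubes. The set $D_Q=\phi_Q^{-1}(I)$ lies in $Z$, and by \eqref{eq:theta} it is mapped by $\Phi$ into the interior of $L$. So all the sets $D_Q$ are disjoint. Their measures are
\[
\nu(D_Q)=(1+o(1))\,\varrho(y_L)\,t_L^N|Q|,
\]
and these add up to at least $\int_I\rho-C\eps-o(1)=1-C\eps-o(1)$. Since $\nu\big(D\,\triangle\,(Z\cap\Phi^{-1}(I))\big)\to0$, assumption (2) holds as well. By Proposition \ref{prop:extremal}, Jensen's inequality and a change of variables,
\[
-\kappa-C\eps^{1/(2p)}-o(1)\le\sum_Q\nu(D_Q)J(A_Q)\le\int_I\rho\,J(A')+C\eps+o(1).
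\]
As $\eps$ is arbitrary, \eqref{eq:claim} follows.

Next, we have
\[
A'A'^T-\Id=h-\lambda(DY+DY^T)+O\big(|h|^2+\lambda^2|DY|^2\big).
\]
Together with \eqref{eq:gain}, this gives
\[
J(A')\le-\Gamma-2\lambda\langle M,DY\rangle+C\big(|h|^2+\lambda^2|DY|^2\big).
\]
We insert this in \eqref{eq:claim}, and use $\frac14\le\rho\le3$ and Lemma \ref{lem:corrector}. The result is
\[
\frac14\int_I\Gamma+\lambda\|g\|_2^2\le\kappa+C_1\int_I|h|^2+C_1\lambda^2\|g\|_2^2+o(1).
\]
The constant $C_1$ does not depend on $\lambda$, $\tau$ or $\Xi$. So we may fix $\lambda\le1/(2C_1)$ and $\tau=1/(24C_1)$ at the outset. Lemma \ref{lem:small} now yields
\[
\frac18\int_I\Gamma+\frac\lambda2\|g\|_2^2\le\kappa+o(1).\qedhere
\]
\end{proof}

It remains to see that bad pairs contribute to this integral. We call a bad pair $(y,t)$ \emph{dominant} if $s(y)\le2t$. In that case $t\le s(y)\le2t$.

\begin{lemma}\label{lem:lower}
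There is $c'>0$, independent of $\kappa$ and of the top frame, such that for large $j$ every dominant pair $(y,t)$ of type {\rm(G)} or {\rm(D)} with $\psi(y)\in\frac34I$ satisfies
\[
\int_{B(\Phi(y),4s(y))}(\Gamma+g^2)\ge c'\,t^N.
\]
\end{lemma}

\begin{proof}
Take a sequence of such pairs and blow up along $B(y,s(y))$. We obtain a model $(\bar U,\bar s)$, as in Lemma \ref{lem:local}(1). The cubes $L$ which meet $B(\Phi(y),4s(y))$ are bounded in number. By Lemma \ref{lem:local}(2) they have $t_L$ comparable to $s(y)$ and $d(y,y_L)\le Cs(y)$. Along a subsequence, their charts $\phi_L$ differ from the chart at $y$ by converging similarities, up to errors $o(1)$. So the maps $\bar V_L$ converge uniformly to the same blow-up of $V$, written in other coordinates. By semiconcavity their gradients converge almost everywhere.

Suppose that the pairs are of type (G). Then $\pi\bar U$ has distortion at least $\eta/2$ on $\overline B_1$. The quantity $\Gamma$ is unchanged by orthogonal changes of coordinates. The map $\pi\bar V-\pi\bar V(0)$ sends $B_3$ into $B_4$ and has Jacobian at least $\frac12$. So by Lemma \ref{lem:model}(2),
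\[
\liminf_j\ s(y)^{-N}\int_{B(\Phi(y),4s(y))}\Gamma\ge\frac12\int_{B_3}\bar\Gamma\ge\frac{c_*}2.
\]

Suppose that the pairs are of type (D). The limit measure is the Lebesgue measure, so each $\varrho(y_L)$ differs by $o(1)$ from $\nu(B(y,t))/(\omega_Nt^N)$, which is outside $[\frac12,\frac32]$. Since $|\det A-1|\le C\sqrt\theta$, we get $|g|\ge\frac14$ on the whole ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E=\psi^{-1}(\frac12I)\cap\{s_0>2\sigma_j\}$. By \eqref{eq:null}, $\nu(E)\to2^{-N}$.

Every $x\in E$ lies in $B(y,100t)$ for some bad pair $(y,t)$ with $t>2\sigma_j$. If this pair is not dominant, there is a bad pair $(y',t')$ with $t'-\frac1{100}d(y,y')>2t$, and then $B(y,100t)\subset B(y',100t')$. The radius at least doubles at each such step, so after finitely many steps we reach a dominant pair.

By the $5r$-covering lemma there are dominant pairs $(y_i,t_i)$ such that the balls $B(y_i,100t_i)$ are disjoint and meet $E$, and the balls $B(y_i,500t_i)$ cover $E$. Hence
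\[
\nu(E)\le C\sum_i\nu(B(y_i,t_i)).
\]
The pairs of type (K) contribute at most $\beta_j^{-1}\nu(B(x_j,N+3)\setminus K)=\beta_j$ to the sum. (If $\beta_j=0$, there are no such pairs.) For the other pairs, $\nu(B(y_i,t_i))\le Ct_i^N$ by Lemma \ref{lem:local}(1), and $\psi(y_i)\in\frac34I$ for large $j$. For $i\ne l$ we have $d(y_i,y_l)\ge100\max\{t_i,t_l\}$. So by Lemma \ref{lem:local}(2) the balls $B(\Phi(y_i),4s(y_i))$ are disjoint, and they lie in $I$. Lemma \ref{lem:lower} and Proposition \ref{prop:energy} give, along a subsequence,
\[
2^{-N}\le\frac{C}{c'}\int_I(\Gamma+g^2)+o(1)\le\frac{C\kappa}{c'}+o(1).
\]
Neither $C$ nor $c'$ depends on $\kappa$. Taking $\kappa$ small, we reach a contradiction.
\end{proof}

\section{Comments and extensions}\label{sec:comments}

\subsection{The converse to the Bourgain-Brezis-Mironescu formula}

On a rectifiable space the limit of $Q_{r,p}$ is computed by the following standard argument; compare \cite{GT,HP}.

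\begin{proposition}\label{prop:rect}
Let $X$ be an $N$-rectifiable PI space. At $\nu$-a.e.\ $x$ the tangent is unique, and it is a normed space $(\R^N,\|\cdot\|_x)$ with the normalised Lebesgue measure. Let $\mathcal B_x$ be its unit ball and $\|\cdot\|_x^*$ the dual norm. Every Lipschitz function $f$ has a differential $df(x)\in\R^N$ almost everywhere, with $\Lip f=\|df\|^*_x$. If $f$ has bounded support, then
\begin{equation}\label{eq:aniso}
\lim_{r\to0}Q_{r,p}(f)=\int_X\fint_{\mathcal B_x}|df(x)\cdot z|^p\,dz\,d\nu(x).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi:F\to\R^N$ be one of the bi-Lipschitz maps in the definition of rectifiability. By Kirchheim's theorem \cite{Kir}, for a.e.\ $x\in F$ there is a norm such that
\[
d(y,y')=\|\Phi(y)-\Phi(y')\|_x+o\big(d(x,y)+d(x,y')\big)\qquad\text{for }y,y'\in F.
\]
For a.e.\ $x$, moreover, $x$ is a $\nu$-density point of $F$, and $\Phi(x)$ is a Lebesgue point, with positive value, of the density of $\Phi_\#(\nu|_F)$. By doubling, $F$ is then $o(r)$-dense in $B(x,r)$. So the maps $(\Phi-\Phi(x))/r$ identify the tangent. Let $df$ be the gradient of a Lipschitz extension of $f\circ\Phi^{-1}$. Where it exists, the blow-up of $f$ is $z\mapsto df(x)\cdot z$. This gives the formula for $\Lip f$ and the pointwise limit of the inner integral in $Q_{r,p}(f)$. Dominated convergence gives \eqref{eq:aniso}.
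\end{proof}

The seminorms $Q_{r,p}^{1/p}$ are uniformly bounded on $W^{1,p}(X,d,\nu)$ by \cite[Lemma 3.4]{Gor}, so the limit then exists for every Sobolev function. In view of Theorem \ref{thm:main}, we obtain the following. If almost every point of a PI space is $\delta$-flat, with $\delta$ small in terms of the data, then its tangents are automatically unique, its differentiable structure has dimension $N$, and $Q_{r,p}(f)$ converges for all $f\in W^{1,p}(X,d,\nu)$.

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Theorem \ref{thm:main} gives (1)$\Rightarrow$(2) and (4)$\Rightarrow$(3), and Theorem \ref{thm:gorny} gives (1)$\Rightarrow$(4). Under (2), the tangent norm at a.e.\ point is, for every $\eta$, within factors $1\pm\eta$ of a Euclidean norm. So it is Euclidean, and (1) holds.

Assume (3), and put
\[
H(x,\xi)=\fint_{\mathcal B_x}|\xi\cdot z|^p\,dz-C_{p,N}\big(\|\xi\|_x^*\big)^p.
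\]
By \eqref{eq:bbm} and \eqref{eq:aniso}, $\int_XH(x,df)\,d\nu=0$ for every Lipschitz $f$ with bounded support. Take $f=k^{-1}\varphi\,\mathrm{dist}(ku,\mathbb Z)$, where $u$ and $\varphi$ are Lipschitz and $\varphi$ has bounded support. Then $df=\pm\varphi\,du+O(1/k)$ almost everywhere. Letting $k\to\infty$, we get $\int_X|\varphi|^pH(x,du)\,d\nu=0$ for all such $\varphi$. Hence $H(x,du)=0$ a.e. We apply this to Lipschitz extensions of the functions $\xi\cdot\Phi$ with $\xi\in\mathbb Q^N$, and conclude that $H(x,\cdot)\equiv0$ for a.e.\ $x$.

The $L^p$-centroid body of a symmetric convex body $\mathcal B$ has the support function $\xi\mapsto\big(C_{p,N}^{-1}\fint_{\mathcal B}|\xi\cdot z|^p\,dz\big)^{1/p}$. By the inequality of Lutwak, Yang and Zhang \cite{LYZ}, its volume is at least $|\mathcal B|$, with equality only for ellipsoids. We have shown that $\mathcal B_x$ equals its own centroid body. So it is an ellipsoid, and (1) holds.
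\end{proof}

\subsection{Spaces with a curvature-dimension bound}

The proof of Theorem \ref{thm:main} uses the doubling and Poincar\'e inequalities only for balls of small radius. It therefore applies to the $\mathrm{CD}(K,N')$ spaces of Lott, Sturm and Villani with $N'<\infty$ and full support, which satisfy both inequalities for bounded radii \cite{Stu,Raj}. For these spaces no assumption on the tangent measures is needed.

\begin{corollary}
Let $X$ be a $\mathrm{CD}(K,N')$ space with $N'<\infty$, and let $N\ge1$. The set of points at which all pointed Gromov-Hausdorff tangents are isometric to the Euclidean space $\R^N$ is covered, for every $\eta\in(0,1)$ and up to a null set, by countably many $\eta$-pieces.
\end{corollary}

\begin{proof}
At such a point every measured tangent is $\R^N$ with a measure $m$ of full support which satisfies $\mathrm{CD}(0,N')$. Hence $m((1-t)y+tF)\ge t^{N'}m(F)$ for compact sets $F$, points $y$ and $t\in(0,1)$; see \cite{Stu}. Take $y=v/(1-t)$ and let $t\to1$. We obtain $m(F+v)\ge m(F)$ for every $v\in\R^N$. So $m$ is a multiple of the Lebesgue measure, and Theorem \ref{thm:main} applies.
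\end{proof}

The corresponding result of Magnabosco, Mondino and Rossi \cite{MMR} allows any unique tangent, but assumes positive and finite densities of a dimension less than $5$.

\subsection{The role of the assumptions}

The number $\delta$ in Theorem \ref{thm:main} comes from a compactness argument and is not explicit. The proof uses the convergence of the measures as well as of the distances, and we do not know whether the former can be dropped. It also uses the Euclidean norm in an essential way, through \eqref{eq:gain} and Lemma \ref{lem:rigid}, and it says nothing about tangent norms which are far from Euclidean. Finally, the Poincar\'e inequality cannot be omitted, although it enters only through Lemma \ref{lem:bounds}.

\begin{example}\label{ex:snow}
Let $X=\R$, with the Lebesgue measure $\nu$ and the distance $d(x,y)=\omega(|x-y|)$, where $\omega(t)=t\log(e+1/t)$. This space is complete and doubling. Since $\omega(\lambda t)/\omega(t)\to\lambda$ as $t\to0$, its tangent at every point is the Euclidean line with the normalised Lebesgue measure. However, $\nu(B(x,r))/r\to0$ at every point. So $X$ contains no nonempty piece, and the conclusion of Theorem \ref{thm:main} fails.
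\end{example}

\end{document}
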